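\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\def \R {\mathbb{R}}
\def \C {\mathbb{C}}
\def \K {\mathbb{K}}
\def \e {\varepsilon}
\newcommand{\norm}[1]{\left \| #1 \right \|}
\newcommand{\pr}[2]{\left \langle {#1} , {#2} \right \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the volume of projections of $\ell_p^n$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Volume, projection, $\ell_p^n$-ball, intrinsic volume, non-central section}
\subjclass[2020]{Primary: 52A38, 52A40. Secondary: 52A20, 52A39}

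\begin{abstract}
Let $B_p^n$ be the unit ball of $\ell_p^n$, and let $P_E$ be the orthogonal projection onto a $k$-dimensional subspace $E$. We prove that the ratio $\vol(P_EB_p^n)/\vol(B_p^k)$ increases with $p\in[1,\infty]$. Barthe and Naor obtained this dual form of the Meyer--Pajor theorem for real hyperplanes in 2002. We establish it in every codimension, for real and complex scalars. In particular, for $1\le p<2$ the coordinate projections of $B_p^n$ are the largest ones. We also show that coordinate subspaces maximize every intrinsic volume of the projections of the cross-polytope, and minimize every intrinsic volume of the central sections of the cube.
\end{abstract}

\maketitle

\section{Introduction and main results}

Sharp estimates for sections and projections of the classical convex bodies are used in the geometry of numbers, in Banach space theory and in probability. Vaaler \cite{Va} proved that no central section of the cube is smaller than a coordinate section of the same dimension. Meyer and Pajor \cite{MeP} extended this to the $\ell_p^n$-balls. They showed that for any $k$-dimensional subspace $E\subset\R^n$, the function
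\[
 p\mapsto \frac{\vol_k(B_p^n\cap E)}{\vol_k(B_p^k)},\qquad 1\le p\le\infty,
\]
is non-decreasing. It equals $1$ at $p=2$, so coordinate sections are maximal for $p\le2$ and minimal for $p\ge2$. The opposite extremal problem goes back to Ball \cite{B}, and there is recent progress on it by Ky \cite{Ky} and by Brazitikos and Eskenazis \cite{BE}. A survey of the area was given by Nayar and Tkocz \cite{NT}.

\medskip

Projections have been harder to handle. They are polar to sections, but polarity does not transfer sharp volume estimates. Barthe and Naor \cite{BN} proved the analogue of the Meyer--Pajor theorem for projections onto hyperplanes of $\R^n$. Their argument starts from Cauchy's projection formula, which is specific to codimension one, and the case of higher codimension remained open. So did its main consequence, that coordinate projections are maximal for $p<2$. For the cross-polytope, $p=1$, this question was considered by Ball \cite{B1}. Ivanov answered it for $k=2,3$ in \cite{I}, and recently for all $k$ in \cite{I1}. For $1<p<2$ and $1<k<n-1$, the maximal projections were, to our knowledge, unknown.

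\medskip

One can ask the same questions about the other intrinsic volumes. K\"onig and Koldobsky \cite{KK} studied the surface area of hyperplane sections of the cube. Ivanov conjectured that Vaaler's theorem holds for the surface area. This was confirmed by Karasev \cite{Ka} for sections of dimension $2$ and $3$, and by Zwierzy\'nski \cite{Z} in all dimensions. We are not aware of such a result for the remaining intrinsic volumes, even for the mean width.

\medskip

Here we prove the dual Meyer--Pajor theorem in full, and we treat all intrinsic volumes for the cube and the cross-polytope. Let $\K\in\{\R,\C\}$ and $B_p^n:=\{y\in\K^n : \norm{y}_p\le1\}$. For a $\K$-linear subspace $E\subset\K^n$ of dimension $k\ge1$, put
\[
 \Phi(E,p):=\frac{\vol(P_EB_p^n)}{\vol(B_p^k)},
\]
where the volume is $k$-dimensional if $\K=\R$ and $2k$-dimensional if $\K=\C$. Clearly $\Phi(E,2)=1$. If $E$ is a coordinate subspace, i.e., is spanned by some of the standard basis vectors $e_i$, then $\Phi(E,p)=1$ for all $p$.

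\begin{theorem}\label{thm: monotone}
Let $E\subset\K^n$ be a $k$-dimensional subspace which is not a coordinate subspace. Then $p\mapsto\Phi(E,p)$ is strictly increasing on $[1,\infty]$. In particular,
\[
 \vol(P_EB_p^n)<\vol(B_p^k)\qquad\text{for } 1\le p<2 .
\]
\end{theorem}

Thus the maximal projections for $1\le p<2$ are exactly the coordinate ones. For $\K=\R$, the case $k=n-1$ is the theorem of Barthe and Naor, and the comparison of $p=1$ with $p=2$ is that of Ivanov.

Our second result concerns the intrinsic volumes $V_j$. Recall that for a $k$-dimensional convex body, $V_0=1$, $V_1$ is proportional to the mean width, $2V_{k-1}$ is the surface area and $V_k$ is the volume.

\begin{theorem}\label{thm: intrinsic}
Let $E\subset\R^n$ be a $k$-dimensional subspace. Then
\begin{align*}
 &(a)\qquad 1\ge\frac{V_1(P_EB_1^n)}{V_1(B_1^k)}\ge\frac{V_2(P_EB_1^n)}{V_2(B_1^k)}\ge\dots\ge\frac{V_k(P_EB_1^n)}{V_k(B_1^k)},\\
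 &(b)\qquad 1\le\frac{V_1(B_\infty^n\cap E)}{V_1(B_\infty^k)}\le\frac{V_2(B_\infty^n\cap E)}{V_2(B_\infty^k)}\le\dots\le\frac{V_k(B_\infty^n\cap E)}{V_k(B_\infty^k)}.
\end{align*}
\end{theorem}

In (a), the bound $1$ was known for the last ratio \cite{I1}. For the first ratio it follows from the Gaussian form of Vaaler's theorem, see \cite{BGMN}. Part (b) contains Vaaler's theorem and its analogue for the surface area.

\medskip

Our approach resembles the one by which K\"onig and Rudelson \cite{KR} bounded non-central sections of the cube, although we do not use their theorems. They attach an auxiliary independent random variable to each coordinate and write the volume as the expectation of a non-negative geometric quantity. In estimating it, they exchange these variables one at a time for more convenient ones. Their variables are uniform on a sphere. In Section \ref{sec: formulas}, we show that the appropriate variables for projections are negative powers of exponential ones: in any codimension, $\vol(P_EB_p^n)$ is a multiple of the expected volume of the projection of a cross-polytope with independent random semi-axes. The parameter $p$ then enters only through the law of the semi-axes. Exchanging them one at a time proves the real case of Theorem \ref{thm: monotone} in Section \ref{sec: monotone}. We have no such formula for complex scalars, and there we make the exchange by a transport map.

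For Theorem \ref{thm: intrinsic}, we write the ratio of consecutive intrinsic volumes as a Gaussian expectation over normal cones. The normal cones of $P_EB_1^n$ are generated by non-central sections of a cube, so we need an estimate for such sections which does not depend on the ambient dimension. As in \cite{KR}, we regard sections as values of log-concave densities and reduce the problem to dimension one. This is carried out in Section \ref{sec: moments}, and Theorem \ref{thm: intrinsic} is deduced in Section \ref{sec: intrinsic}.

\section{Volume formulas}\label{sec: formulas}

Let $1<p<\infty$ and $\frac1p+\frac1q=1$. Let $\xi,\xi_1,\dots,\xi_n$ be independent standard exponential random variables, and set
\begin{equation}\label{eq: R}
 R_i:=\frac{\xi_i^{-1/q}}{\Gamma(1/p)},\qquad\text{so that}\quad \E R_i=1 .
\end{equation}
Fix a $k$-dimensional subspace $E\subset\R^n$, write $v_i:=P_Ee_i$, and define
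\[
 \Psi(r_1,\dots,r_n):=\frac{\vol_k\big(\conv(\pm r_1v_1,\dots,\pm r_nv_n)\big)}{\vol_k(B_1^k)},\qquad r_1,\dots,r_n>0 .
\]

\begin{proposition}\label{prop: formula}
The function $\Psi$ is convex in each variable, and
\[
 \Phi(E,p)=\E\Psi(R_1,\dots,R_n).
\]
\end{proposition}

For $k=1$, this is the familiar identity $\E\max_iR_i|a_i|=\norm{a}_q$ for max-stable variables, cf. Molchanov \cite{Mo}. The convexity is a special case of a theorem of Rogers and Shephard \cite{RS}, and it also comes out of our proof.

The main step is one-dimensional. For non-negative functions on $\R$, let
\[
 (f\star\phi)(x):=\sup_{y\in\R}f(y)\phi(x-y).
\]
We use the kernels $f_p(y):=e^{-|y|^p}$ and $g_\rho(y):=e^{-|y|/\rho}$, $\rho>0$.

\begin{lemma}\label{lem: one dim}
Let $\phi:\R\to[0,\infty)$ be log-concave, upper semicontinuous and tending to zero at infinity. Then $\rho\mapsto\int_\R g_\rho\star\phi$ is convex on $(0,\infty)$. For the random value $\rho=\xi^{-1/q}/p$,
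\[
 \int_\R f_p\star\phi=\E\int_\R g_\rho\star\phi .
\]
\end{lemma}

\begin{proof}
We may assume that $\max\phi=1$. The maximum is attained on an interval $[b,c]$, where all the functions $f_p\star\phi$ and $g_\rho\star\phi$ equal $1$. By reflection and translation, it suffices to prove both claims for the integrals over $[c,\infty)$, with $c=0$. For $x\ge0$, the supremum defining $\star$ can then be restricted to $0\le y\le x$.

Let $\mathcal W$ be the class of convex lower semicontinuous functions $W:[0,\infty)\to[0,\infty]$ which vanish at $0$ and nowhere else. It contains the restrictions of $-\log\phi$, $-\log f_p$ and $-\log g_\rho$, and it is closed under the operation
\[
 (U\square W)(x):=\min_{0\le y\le x}\big(U(y)+W(x-y)\big).
\]
For $W\in\mathcal W$ and $s>0$, let $z_W(s)$ be the smallest minimizer of $W(z)-sz$, and put $a_W(s):=\exp(-W(z_W(s)))$. If there is no minimizer, put $z_W(s)=\infty$ and $a_W(s)=0$. The function $a_W$ is non-increasing.

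In the interior $D$ of $\{W<\infty\}$, the right derivative $W'$ is positive, and $W'(z)<s$ exactly when $z<z_W(s)$. Hence
\[
 1-a_W(s)=\int_D W'(z)e^{-W(z)}\,\mathbf 1_{\{W'(z)<s\}}\,dz .
\]
Integrating against $s^{-2}ds$, we get $\int_0^\infty(1-a_W(s))s^{-2}ds=\int_0^\infty e^{-W}$.

The minimizers of $(U\square W)(x)-sx$ are exactly the sums of a minimizer of $U(y)-sy$ and a minimizer of $W(z)-sz$, and the minimal values add. Therefore $a_{U\square W}=a_Ua_W$, and
\begin{equation}\label{eq: linear}
 \int_0^\infty e^{-U\square W}=\int_0^\infty\big(1-a_U(s)a_W(s)\big)\,\frac{ds}{s^2}.
\end{equation}
Take $W=-\log\phi$. For $U(y)=y/\rho$, we have $a_U(s)=\mathbf 1_{\{s\le1/\rho\}}$. In this case \eqref{eq: linear} equals
\[
 \int_0^\infty e^{-W}+\int_0^\rho a_W(1/t)\,dt,
\]
which is convex in $\rho$. For $U(y)=y^p$, we have
\[
 a_U(s)=\exp\big(-(s/p)^q\big)=\E\mathbf 1_{\{s\le p\,\xi^{1/q}\}}.
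\]
The integrand in \eqref{eq: linear} is non-negative and affine in $a_U$, so the second claim follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: formula}]
For functions $h_1,\dots,h_n$, each equal to $f_p$ or to some $g_\rho$, set
\[
 \Lambda(h_1,\dots,h_n):=\int_E\max\Big\{\prod_{i=1}^nh_i(y_i) : \sum_{i=1}^ny_iv_i=x\Big\}\,dx .
\]
Fix $h_2,\dots,h_n$. If $v_1=0$, then $\Lambda$ does not depend on $h_1$. Otherwise, let $F(x)$ be the same maximum taken over the indices $i\ge2$, with $F(x)=0$ if $x$ has no such representation. The function $F$ is log-concave, and the sets $\{F\ge t\}$, $t>0$, are compact. Moreover,
\[
 \Lambda(h_1,\dots,h_n)=|v_1|\int_{E\cap v_1^\perp}\Big(\int_\R h_1\star\phi_w\Big)\,dw,\qquad \phi_w(t):=F(w+tv_1).
\]
By Lemma \ref{lem: one dim}, $\Lambda(g_\rho,h_2,\dots,h_n)$ is convex in $\rho$, and its expectation for $\rho=\xi_1^{-1/q}/p$ is $\Lambda(f_p,h_2,\dots,h_n)$. The same holds for every other index. Consequently,
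\[
 \Lambda(f_p,\dots,f_p)=\E\Lambda(g_{\rho_1},\dots,g_{\rho_n}),\qquad \rho_i:=\frac{\xi_i^{-1/q}}{p}=\Gamma\Big(1+\frac1p\Big)R_i .
\]
For a norm on $E$ with unit ball $K$, one has $\int_Ee^{-\|x\|^p}dx=\Gamma(1+\frac kp)\vol_k(K)$. Since $\Gamma(1+\frac kp)\vol_k(B_p^k)=(2\Gamma(1+\frac1p))^k$, this gives
\[
 \Lambda(f_p,\dots,f_p)=2^k\,\Gamma\Big(1+\frac1p\Big)^k\Phi(E,p),\qquad
 \Lambda(g_{r_1},\dots,g_{r_n})=2^k\,\Psi(r_1,\dots,r_n).
\]
As $\Psi$ is homogeneous of degree $k$, both assertions follow.
\end{proof}

\begin{remark}
If $E=a^\perp$ with $|a|=1$, Cauchy's formula gives $\Psi(r)=r_1\cdots r_n\,\E|\sum_i\e_ia_i/r_i|$ with independent random signs $\e_i$. Absorbing the factor $R_1\cdots R_n$ into the probability measure, we recover the formula of Barthe and Naor \cite{BN}.
\end{remark}

We turn to intrinsic volumes. Let $K$ be a $k$-dimensional polytope in $E$ with support function $h_K$. For a face $F$ of $K$, let $N_F\subset E$ be its normal cone, and let $\gamma$ denote the standard Gaussian measure in the span of that cone. Then, see \cite[Section 4.2]{Sch},
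\begin{equation}\label{eq: Vj}
 V_j(K)=\sum_{\dim F=j}\vol_j(F)\,\gamma(N_F).
\end{equation}
Let $Y_F$ be a random vector distributed according to $\gamma$ conditioned on $N_F$. The next statement is a Gaussian form of the classical representation of $V_{j+1}$ by the $j$-th area measure.

\begin{proposition}\label{prop: ratio}
For $0\le j<k$,
\[
 (j+1)V_{j+1}(K)=\sqrt{2\pi}\sum_{\dim F=j}\vol_j(F)\,\gamma(N_F)\,\E h_K(Y_F).
\]
Thus $(j+1)V_{j+1}(K)/V_j(K)$ is a weighted average of the numbers $\sqrt{2\pi}\,\E h_K(Y_F)$ over the $j$-dimensional faces.
\end{proposition}

\begin{proof}
Choose $x_F\in F$, so that $h_K(u)=\pr{x_F}{u}$ on $N_F$. The facets of $N_F$ are the cones $N_G$, where $G\supset F$ is a $(j+1)$-dimensional face. The inner unit normal of $N_F$ along $N_G$ is the outer unit normal $\nu_{F,G}$ of $G$ along $F$. By the divergence theorem,
\[
 \sqrt{2\pi}\int_{N_F}\pr{x_F}{u}\,d\gamma(u)=\sum_{G\supset F}\pr{x_F}{\nu_{F,G}}\gamma(N_G).
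\]
Multiply by $\vol_j(F)$ and sum over $F$. Since $\sum_{F\subset G}\vol_j(F)\pr{x_F}{\nu_{F,G}}=(j+1)\vol_{j+1}(G)$, the claim follows from \eqref{eq: Vj}.
\end{proof}

\section{Monotonicity for all codimensions}\label{sec: monotone}

The function $\Phi(E,\cdot)$ is continuous on $[1,\infty]$. Hence Theorem \ref{thm: monotone} will follow once we show that $\Phi(E,p)<\Phi(E,\tilde p)$ for $1<p<\tilde p<\infty$. We fix such exponents, and define $\tilde R_i$ by \eqref{eq: R} with $\tilde p$ in place of $p$. The next lemma says that $\tilde R_i$ is more spread out than $R_i$.

\begin{lemma}\label{lem: convex order}
Let $\psi:(0,\infty)\to[0,\infty)$ be convex, with $\psi(t)\le C(1+t)$. Then $\E\psi(R_1)\le\E\psi(\tilde R_1)$, and the inequality is strict unless $\psi$ is affine.
\end{lemma}

\begin{proof}
We have $\tilde R_1=cR_1^\theta$ with $c>0$ and $\theta>1$. Let $t_0>0$ solve $ct_0^\theta=t_0$. Almost surely, $R_1$ lies strictly between $t_0$ and $\tilde R_1$. Subtract from $\psi$ a supporting affine function at $t_0$, and call the difference $\psi_0$. It is non-increasing to the left of $t_0$ and non-decreasing to the right, so $\psi_0(R_1)\le\psi_0(\tilde R_1)$. By convexity, this inequality is strict whenever $\psi_0(R_1)>0$. That event has positive probability unless $\psi$ is affine. Since $\E R_1=\E\tilde R_1$, the lemma follows.
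\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: monotone} for $\K=\R$]
As $E$ is not a coordinate subspace, more than $k$ of the vectors $v_i$ are non-zero. After renumbering, $v_1\ne0$ and $v_2,\dots,v_n$ span $E$.

By Carath\'eodory's theorem, $\conv(\pm r_iv_i)$ is covered by the absolute convex hulls of $k$-tuples of the vectors $r_iv_i$. Thus $\Psi(r)\le C\prod_i(1+r_i)$, and Lemma \ref{lem: convex order} applies to each of the functions
\[
 \psi_i(t):=\E\Psi(\tilde R_1,\dots,\tilde R_{i-1},t,R_{i+1},\dots,R_n).
\]
For fixed $r_2,\dots,r_n$, the convex function $t\mapsto\Psi(t,r_2,\dots,r_n)$ is constant near $0$ and tends to infinity with $t$, so it is not affine. Therefore the average $\psi_1$ of these functions is not affine either. By Proposition \ref{prop: formula},
\[
 \Phi(E,p)=\E\psi_1(R_1)<\E\psi_1(\tilde R_1)=\E\psi_2(R_2)\le\dots\le\E\psi_n(\tilde R_n)=\Phi(E,\tilde p).\qedhere
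\]
\end{proof}

In the complex case we transport each coordinate, as in Barthe's proof of the reverse Brascamp--Lieb inequality \cite{Ba}. Contracting transports were applied to Vaaler's theorem by Akopyan, Hubard and Karasev \cite{AHK}. Let
\[
 f(t):=e^{-\alpha t^p},\qquad \tilde f(t):=e^{-\beta t^{\tilde p}},
\]
where $\alpha,\beta>0$ are chosen so that $f(|y|)$ and $\tilde f(|y|)$ are probability densities on $\C$. Define an increasing diffeomorphism $T$ of $(0,\infty)$ by $\int_0^{T(t)}s\tilde f(s)\,ds=\int_0^tsf(s)\,ds$. Then
\begin{equation}\label{eq: transport}
 \tilde f(T(t))\;T'(t)\,\frac{T(t)}{t}=f(t).
\end{equation}

\begin{lemma}\label{lem: contraction}
For all $t>0$, we have $T(t)<t$ and $T'(t)\le1$.
\end{lemma}

\begin{proof}
For $b\ge0$, consider $D_b(s):=\int_0^{s+b}tf(t)\,dt-\int_0^st\tilde f(t)\,dt$. This function tends to $0$ as $s\to\infty$, and $D_b'(s)$ has the sign of
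\[
 \omega_b(s):=\log(1+b/s)-\alpha(s+b)^p+\beta s^{\tilde p}.
\]
The function $\omega_0$ is first negative and then positive, and $D_0(0)=0$. Hence $D_0<0$ on $(0,\infty)$, which means that $T(t)<t$.

Let $b>0$. Then $\omega_b$ tends to $+\infty$ at both ends of $(0,\infty)$, and
\[
 s^{1-\tilde p}\omega_b'(s)=-\frac{b}{s^{\tilde p}(s+b)}-\alpha p\,\frac{(s+b)^{p-1}}{s^{\tilde p-1}}+\beta\tilde p
\]
is strictly increasing. So $D_b$ starts from a positive value, increases, decreases, and finally increases to $0$. Therefore $\{D_b<0\}$ is an interval unbounded to the right. Its translate by $b$ is the set $\{t : t-T(t)>b\}$. Since $b>0$ is arbitrary, $t-T(t)$ is non-decreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: monotone} for $\K=\C$]
Deleting the coordinates which vanish on $E$ does not change $\Phi$. So we may assume that there are none, and that $E^\perp\neq\{0\}$. We have
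\begin{equation}\label{eq: complex Phi}
 \Phi(E,p)=\int_E\max\Big\{\prod_{i=1}^nf(|y_i|) : P_Ey=x\Big\}\,dx .
\end{equation}
Indeed, the right side is $\vol(P_EB_p^n)$ times a factor depending only on $k$ and $p$, and it equals $1$ for coordinate subspaces. The same formula holds for $\tilde p$ and $\tilde f$.

Identify $\C^n$ with $\R^{2n}$, write $t_i=|u_i|^{q-1}$, and define
\[
 J(u):=\Big(t_i\frac{u_i}{|u_i|}\Big)_{i=1}^n,\qquad \tilde J(u):=\Big(T(t_i)\frac{u_i}{|u_i|}\Big)_{i=1}^n,
\]
with $i$-th coordinate $0$ if $u_i=0$. Both maps are gradients of strictly convex functions of superlinear growth. Hence $P_EJ$ and $P_E\tilde J$ are bijections of $E$. For $u\in E$, the gradient of $\norm{y}_p^p/p$ at $y=J(u)$ is $u$, which is orthogonal to $E^\perp$. Thus $J(u)$ attains the maximum in \eqref{eq: complex Phi} for $x=P_EJ(u)$.

Let $E_0$ be the set of $u\in E$ without zero coordinates. Its complement in $E$ is a finite union of manifolds of lower dimension, on each of which $J$ is smooth. So $P_EJ$ maps this complement to a null set. For $u\in E_0$, let $A$ and $\tilde A$ be the differentials of $J$ and $\tilde J$. Denote the compression of an operator to a subspace by a subscript. Changing variables, we get
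\[
 \Phi(E,p)=\int_{E_0}\prod_{i=1}^nf(t_i)\,\det A_E\,du,\qquad
 \Phi(E,\tilde p)\ge\int_{E_0}\prod_{i=1}^n\tilde f(T(t_i))\,\det\tilde A_E\,du .
\]
The operators $A$ and $\tilde A$ are positive definite. In the $i$-th coordinate plane they have the common eigenvectors $u_i$ and $\mathbf iu_i$, and the eigenvalues of $\tilde A$ are those of $A$ multiplied by $T'(t_i)$ and $T(t_i)/t_i$, respectively. By \eqref{eq: transport},
\[
 \prod_{i=1}^n\tilde f(T(t_i))\,\det\tilde A=\prod_{i=1}^nf(t_i)\,\det A .
\]
In view of Jacobi's identity $\det A_E=\det A\cdot\det(A^{-1})_{E^\perp}$, it remains to show that
\[
 \det(\tilde A^{-1})_{E^\perp}>\det(A^{-1})_{E^\perp}.
\]
By Lemma \ref{lem: contraction}, the operator $\tilde A^{-1}-A^{-1}$ is positive semidefinite, and its kernel lies in $\R u_1\times\dots\times\R u_n$. This kernel cannot contain the non-zero complex subspace $E^\perp$. So the compression of $\tilde A^{-1}-A^{-1}$ to $E^\perp$ is positive semidefinite and non-zero, which gives the strict inequality.
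\end{proof}

\section{Gaussian moment estimates}\label{sec: moments}

To apply Proposition \ref{prop: ratio}, we need two estimates for conditioned Gaussian vectors. The first concerns non-central sections of a cube. For $b>0$, let $f_0$ be the density of a standard normal variable conditioned on $[-b,b]$, and let $\sigma^2=\sigma^2(b)$ be its variance. Integration by parts gives
\begin{equation}\label{eq: sigma}
 1-\sigma^2=2bf_0(b).
\end{equation}
We begin with an inequality on the line.

\begin{lemma}\label{lem: marginal}
Let $X$ have density $f=wf_0$ on $[-b,b]$, where $w$ is log-concave and upper semicontinuous, and let $m=\E X$. Then
\[
 \E X^2\ge\sigma^2\big(\Var X+(b-m)f(b)+(b+m)f(-b)\big).
\]
\end{lemma}

\begin{proof}
Put $\Sigma=f(b)+f(-b)$ and $\Delta=f(b)-f(-b)$. By reflection, we may assume that $\Delta\ge0$. The claim can be written as
\begin{equation}\label{eq: goal}
 (1-\sigma^2)\E X^2\ge\sigma^2b\,\Sigma-\sigma^2m(m+\Delta).
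\end{equation}

\emph{Case 1: $w(0)\ge w(b)$.} Then $w\ge w(b)$ on $[0,b]$ and $w\ge w(-b)$ on $[-b,0]$. So
\[
 e:=f-\big(w(b)\mathbf 1_{(0,b]}+w(-b)\mathbf 1_{[-b,0)}\big)f_0
\]
is non-negative, and $\int e\le1$. By \eqref{eq: sigma},
\[
 (1-\sigma^2)\E X^2=\sigma^2b\,\Sigma+(1-\sigma^2)\int t^2e(t)\,dt .
\]
This proves \eqref{eq: goal} if $m\ge0$. If $m<0$, we use $\int_0^btf_0(t)\,dt\ge\sigma^2/(2b)$ to get
\[
 -\int te(t)\,dt=|m|+\frac{\Delta}{f_0(b)}\int_0^btf_0(t)\,dt\ge|m|+\frac{\sigma^2\Delta}{1-\sigma^2}.
\]
The Cauchy--Schwarz inequality now yields $(1-\sigma^2)\int t^2e(t)\,dt\ge4\sigma^2|m|\Delta$, and \eqref{eq: goal} follows again.

\emph{Case 2: $w(0)<w(b)$.} Then $w(t)\ge w(0)\ge w(-t)$ for $t\in[0,b]$, and in particular $m\ge0$. Define
\[
 \chi(t):=(1-\sigma^2)\Big(e^{t^2/2}\int_0^te^{-s^2/2}\,ds-t\Big).
\]
This function is odd, increasing, and convex on $[0,b]$. It satisfies $\chi'(t)-t\chi(t)=(1-\sigma^2)t^2$, and $\chi(b)=\sigma^2b$ by \eqref{eq: sigma}. Hence $\chi(t)\le\sigma^2t$ on $[0,b]$. Since $f(t)\ge f(-t)$ there, we obtain
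\[
 c:=\E\chi(X)\le\sigma^2m .
\]
Let $[a,b]$ be the support of $f$, write $w=e^{-W}$ on $(a,b)$, and put $\eta=\chi-c$. The function $w$ is absolutely continuous on $[a,b]$, so integration by parts gives
\[
 (1-\sigma^2)\E X^2+cm=\E\big(\eta'(X)-X\eta(X)\big)=\eta(b)f(b)-\eta(a)f(a)+\E\big(\eta(X)W'(X)\big).
\]
The last expectation is non-negative, because $\eta$ and $W'$ are non-decreasing and $\E\eta(X)=0$. Also $-\eta(a)f(a)\ge-\eta(-b)f(-b)$: either $a=-b$, or $f(-b)=0$ and $\eta(a)\le0$. Therefore
\[
 (1-\sigma^2)\E X^2\ge\sigma^2b\,\Sigma-c(m+\Delta).
\]
As $m+\Delta\ge0$ and $c\le\sigma^2m$, this implies \eqref{eq: goal}.
\end{proof}

Summing this inequality over the coordinates gives a bound which depends neither on the dimension of the cube nor on the position of the section.

\begin{proposition}\label{prop: non-central}
Let $H\subset\R^N$ be an $l$-dimensional affine subspace such that $G=H\cap[-1,1]^N$ has dimension $l$. Then the function
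\[
 b\mapsto M_G(b)\Big/\Big(\int_{-b}^be^{-t^2/2}dt\Big)^l,\qquad\text{where}\quad M_G(b):=\int_{bG}e^{-|x|^2/2}\,dx,
\]
is non-increasing on $(0,\infty)$.
\end{proposition}

For central sections, this is due to Barthe, Gu\'edon, Mendelson and Naor \cite{BGMN}.

\begin{proof}
If $l=0$, then $G=\{x\}$ and $M_G(b)=e^{-b^2|x|^2/2}$, so assume that $l\ge1$. Let $X$ have density proportional to $e^{-|x|^2/2}$ on $bG$. From $M_G(b)=b^l\int_Ge^{-b^2|x|^2/2}dx$, we get $bM_G'(b)/M_G(b)=l-\E|X|^2$. The corresponding quantity for the denominator is $l-l\sigma^2$. So we have to prove that $\E|X|^2\ge l\sigma^2$.

Deleting the coordinates which are constant on $H$ can only decrease $|X|$, so we may assume that there are none. The density $f_i$ of $X_i$ is given at each $t\in[-b,b]$ by integration over the slice $bG\cap\{x_i=t\}$. By Pr\'ekopa's theorem, $e^{t^2/2}f_i(t)$ is log-concave, so Lemma \ref{lem: marginal} applies to $X_i$.

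Let $m=\E X$, and consider the vector field $(x-m)e^{-|x|^2/2}/M_G(b)$, which is tangent to $bH$. The integral of its divergence over $bG$ is $l-\E\pr{X}{X-m}$. Its flux through $bG\cap\{x_i=\pm b\}$ is $(b\mp m_i)f_i(\pm b)\ge0$. Every facet of $bG$ is of this form for at least one $i$. Therefore
\[
 l\le\sum_i\big(\Var X_i+(b-m_i)f_i(b)+(b+m_i)f_i(-b)\big)\le\frac{\E|X|^2}{\sigma^2}.\qedhere
\]
\end{proof}

The second estimate concerns Gaussian vectors conditioned on an orthant. Write $\mu:=\sqrt{2/\pi}$.

\begin{proposition}\label{prop: orthant}
Let $Q$ be a positive definite $l\times l$ matrix with $Q\le I$, and let $Y$ have density proportional to $e^{-\pr{Qy}{y}/2}$ on $[0,\infty)^l$. Then
\[
 \E\sum_{i=1}^lY_i\ge\mu\,l .
\]
\end{proposition}

\begin{proof}
Let $m_i=\E Y_i$, let $d_i$ be the density of $Y_i$ at $0$, and put $\tau_i=m_i-d_i$. Integrating the gradient of the density of $Y$ over the orthant gives $d=Qm$. Hence
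\begin{equation}\label{eq: dtau}
 \sum_{i=1}^ld_i\tau_i=\pr{Qm}{(I-Q)m}\ge0 .
\end{equation}

Let $\Theta$ be a centered Gaussian vector with covariance $I-Q$. Then
\[
 e^{-\pr{Qy}{y}/2}=\E e^{\pr{\Theta}{y}-|y|^2/2}.
\]
So the law of $Y_i$ is a mixture of normal laws $N(\theta,1)$ conditioned on $[0,\infty)$. Such a law has density
\[
 \lambda(\theta):=e^{-\theta^2/2}\Big/\int_{-\infty}^\theta e^{-s^2/2}\,ds
\]
at $0$, and its mean is $\theta+\lambda(\theta)$. Thus $d_i$ and $\tau_i$ are the averages of $\lambda(\theta)$ and $\theta$ with respect to the mixing measure. Sampford \cite{Sa} proved that $\lambda$ is convex on $\R$. Since $\lambda(0)=\mu$ and $\lambda'(0)=-\mu^2$, it follows that
\[
 \delta_i:=d_i-\mu+\mu^2\tau_i\ge0 .
\]
Put $c=(1-\mu^2)/\mu<\frac12$. Substituting $m_i=d_i+\tau_i$ and $d_i=\mu-\mu^2\tau_i+\delta_i$, we find
\begin{equation}\label{eq: identity}
 m_i-\mu-c\,d_i\tau_i=\delta_i(1-c\tau_i)+c\mu^2\tau_i^2 .
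\end{equation}
This is non-negative if $c\tau_i\le1$. Suppose that $c\tau_i>1$, so that $m_i\ge\tau_i>2$. The density of $Y_i$ is log-concave, so its hazard rate is non-decreasing and $\mathbb P(Y_i>t)\le e^{-d_it}$. Hence $d_i\tau_i\le d_im_i\le1$, and the left side of \eqref{eq: identity} exceeds $2-\mu-c>0$.

In both cases $m_i\ge\mu+c\,d_i\tau_i$. Summing over $i$ and using \eqref{eq: dtau} finishes the proof.
\end{proof}

\section{Bounds for intrinsic volumes}\label{sec: intrinsic}

We can now prove Theorem \ref{thm: intrinsic}. Fix $0\le j<k$. For $K=B_1^k$ and for $K=B_\infty^k$, the number $\E h_K(Y_F)$ is the same for all $j$-dimensional faces. By Proposition \ref{prop: ratio}, and since $V_0=1$, it is enough to compare $\E h_K(Y_F)$ with this number for each $j$-dimensional face of the projection or section. As before, $v_i=P_Ee_i$.

\medskip

(a) Let $K=P_EB_1^n=\conv(\pm v_1,\dots,\pm v_n)$, so that $h_K(u)=\norm{u}_\infty$ on $E$. By continuity, we may assume that any $k+1$ points $\e_iv_i$ with distinct indices and signs $\e_i=\pm1$ are affinely independent, since this holds for a dense set of subspaces. Then a $j$-dimensional face $F$ contains exactly $j+1$ of these points, say $\e_iv_i$ for $i\le j+1$, and
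\[
 N_F=\{u\in E : \e_iu_i=\norm{u}_\infty\text{ for }i\le j+1\}=\{b\,(\e,x) : b\ge0,\ x\in G\}.
\]
Here $\e=(\e_1,\dots,\e_{j+1})$, and
\[
 G=\{x\in[-1,1]^{n-j-1} : (\e,x)\in E\}
\]
is a section of a cube of dimension $l=k-j-1$, in general non-central.

In the coordinates $(b,x)$, the Lebesgue measure on $N_F$ is proportional to $b^l\,db\,dx$. Hence $h_K(Y_F)$ has density proportional to
\[
 e^{-(j+1)b^2/2}M_G(b),\qquad b>0 .
\]
For a $j$-dimensional face of $B_1^k$, we get the same expression with $G=[-1,1]^l$. By Proposition \ref{prop: non-central}, the ratio of the first density to the second is non-increasing, so the first has the smaller mean. Therefore
\[
 \frac{V_{j+1}(P_EB_1^n)}{V_j(P_EB_1^n)}\le\frac{V_{j+1}(B_1^k)}{V_j(B_1^k)},
\]
which proves (a).

\medskip

(b) Let $K=B_\infty^n\cap E=\{x\in E : |\pr{x}{v_i}|\le1\text{ for all }i\}$, and let $F$ be a $j$-dimensional face. The cone $N_F$ is generated by those vectors $\e_iv_i$ for which $\e_ix_i=1$ on $F$. Triangulate it into simplicial cones, each generated by $k-j$ of these vectors. On such a cone, write $u=\sum_{i\in I}y_i\e_iv_i$ with $y_i\ge0$. Then
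\[
 h_K(u)=\sum_{i\in I}y_i\qquad\text{and}\qquad |u|^2=\pr{Qy}{y},
\]
where $Q$ is the Gram matrix of the generators. They are projections of orthonormal vectors, so $Q\le I$. The same observation on simplicial cones underlies Ivanov's proof in \cite{I1}.

Applying Proposition \ref{prop: orthant} on each simplicial cone, we obtain $\E h_K(Y_F)\ge\mu(k-j)$. Since $V_j(B_\infty^k)=2^j\binom kj$, Proposition \ref{prop: ratio} gives
\[
 \frac{V_{j+1}(B_\infty^n\cap E)}{V_j(B_\infty^n\cap E)}\ge\frac{2(k-j)}{j+1}=\frac{V_{j+1}(B_\infty^k)}{V_j(B_\infty^k)}.
\]
This proves (b). \qed

\begin{remark}
All inequalities in Theorem \ref{thm: intrinsic} are equalities for coordinate subspaces. Since $B_1^n\cap E\subset P_EB_1^n$, part (a) also shows that coordinate sections of the cross-polytope maximize every intrinsic volume. We do not know whether $V_j(P_EB_p^n)\le V_j(B_p^k)$ for $1<p<2$ and $1<j<k$. Theorem \ref{thm: monotone} and Kubota's formula show that $V_j(P_EB_p^n)/\vol_j(B_p^j)$ is non-decreasing in $p$, but this is not the normalization needed for that question.
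\end{remark}

\end{document}
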